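\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\AL}{\mathrm{AL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\thin}{\mathrm{thin}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Typical arithmetic hyperbolic manifolds]{Almost All Arithmetic Hyperbolic $3$-Manifolds Lie in Finitely Many Commensurability Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
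We show that, when ordered by volume, almost all arithmetic hyperbolic $3$-manifolds cover one of finitely many orbifolds, and that they do not converge to $\BH^3$ in the sense of Benjamini and Schramm. The same holds for arithmetic hyperbolic $n$-orbifolds with $3\le n\le 8$. In these dimensions the number $\AL_H(x)$ of arithmetic lattices of covolume at most $x$ therefore satisfies
$$
\limsup_{x\to\infty}\frac{\log \AL_H(x)}{x\log x}=\max_\Gamma\frac{\sigma(\Gamma)}{\covol(\Gamma)},
$$
where $\sigma(\Gamma)$ is the factorial rate of subgroup growth of $\Gamma$. The main tool is a bound with a small explicit constant for the number of generators of a lattice, obtained from a sparse random set of points.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be the group of orientation preserving isometries of $\BH^n$. The covolume of a lattice $\Gamma<H$ is the volume of $\Gamma\backslash\BH^n$, and $\AL_H(x)$ is the number of conjugacy classes of arithmetic lattices with covolume at most $x$. Following the count of hyperbolic manifolds in \cite{BGLM}, Belolipetsky, Gelander, Lubotzky and Shalev \cite{BGLS} proved that $\log\AL_H(x)$ has order $x\log x$ for every $n\ge2$. For $n=2$ they found the constant $1/2\pi$, and showed that the subgroups of any one arithmetic lattice already achieve it. In higher rank the situation is opposite. Belolipetsky and Lubotzky \cite{BL} showed that the lattices far outnumber the congruence subgroups of any single one, because fields of growing degree contribute.

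For $n\ge 3$ the bounds of \cite{BGLS} do not say where most arithmetic lattices come from, or what they look like. We answer the first question, and part of the second, in dimensions $3$ to $8$. All manifolds are oriented and of finite volume.

\begin{thm}\label{thm:manifolds}
There is a finite set of arithmetic hyperbolic $3$-orbifolds with the following property. For $x\gg0$, among the arithmetic hyperbolic $3$-manifolds of volume at most $x$, the proportion that cover none of these orbifolds is at most $x^{-x/1000}$.
\end{thm}

When torsion is allowed we can treat more dimensions. Define $a_n>b_n$ by
$$
\begin{array}{c|cccccc}
n&3&4&5&6&7&8\\ \hline
a_n&0.136&0.227&0.237&0.120&0.063&0.027\\
b_n&0.135&0.106&0.068&0.044&0.030&0.020
\end{array}
$$

\begin{thm}\label{thm:lattices}
Let $3\le n\le 8$. There is a finite set $\mathcal F$ of maximal arithmetic lattices in $H$ such that for $x\gg0$:
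\begin{itemize}
\item[(i)] $\AL_H(x)\ge x^{a_nx}$;
\item[(ii)] at most $x^{b_nx}$ of the classes counted by $\AL_H(x)$ contain no subgroup of a member of $\mathcal F$.
\end{itemize}
\end{thm}

Let $s_m(\Gamma)$ be the number of subgroups of $\Gamma$ of index at most $m$, and put
$$
\sigma(\Gamma)=\limsup_{m\to\infty}\frac{\log s_m(\Gamma)}{m\log m}.
$$

\begin{cor}\label{cor:rate}
For $3\le n\le8$,
$$
\limsup_{x\to\infty}\frac{\log \AL_H(x)}{x\log x}=\max_\Gamma\frac{\sigma(\Gamma)}{\covol(\Gamma)},
$$
where $\Gamma$ runs over the arithmetic lattices of $H$. The maximum is attained, and only in finitely many commensurability classes.
\end{cor}

So these dimensions show a third kind of behavior. The full growth is achieved by some commensurability classes, unlike in higher rank, but only by finitely many, unlike in dimension two.

Our next result concerns the shape of a typical quotient. Call $z\in\BH^n$ \emph{$R$-thick} for $\Gamma$ if $d(z,\gamma z)\ge R$ for all $\gamma\in\Gamma\setminus\{1\}$. Let $\thin_R(\Gamma)$ be the volume of the image in $\Gamma\backslash\BH^n$ of the remaining points. A sequence of quotients converges to $\BH^n$ in the sense of Benjamini and Schramm if $\thin_R/\covol\to0$ for every $R$. Random covers of a closed surface converge \cite{MP}, and in a simple group of higher rank so does every sequence of lattices with covolume tending to infinity \cite{7s}. Here convergence is extremely rare.

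\begin{thm}\label{thm:thin}
Let $3\le n\le8$. There are $R,\theta>0$ such that, for $x\gg0$, all but at most $x^{b_nx}$ of the classes counted by $\AL_H(x)$ satisfy $\thin_R(\Gamma)>\theta x$. In particular this inequality holds for almost all arithmetic lattices of covolume at most $x$ and, when $n=3$, for almost all torsion free ones.
\end{thm}

We stress what is not proved. We do not find the value of the constant in Corollary \ref{cor:rate}, and we do not show that the upper limit is a limit. Both questions are reduced to the subgroup growth of finitely many groups, but our proof does not list these groups. For $n\ge9$ our upper bounds remain valid, but we know of no lower bound that exceeds them.

\medskip

We turn to the ingredients of the proofs. The upper bound in \cite{BGLS} comes from the inequality $d(\Gamma)\le C\,\covol(\Gamma)$ for the minimal number of generators. Its constant is derived from the Margulis lemma and is far too large for our purpose. We show that a large constant is needed only on the thin part. Let $\omega_k$ be the volume of the unit $k$-sphere, and put
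\begin{equation}\label{eq:kappa}
c_n=\frac{(n-1)^3\,\omega_{n-1}}{2^{n+1}\,\omega_{n-2}^2},\qquad
\kappa_3=0.1349,\qquad \kappa_n=c_n\quad(n\ge4).
\end{equation}
For $n=3,\dots,8$ the values of $c_n$ are
$$
\frac1{2\pi},\quad \frac{27}{256},\quad \frac{2}{3\pi^2},\quad \frac{1125}{8192\pi},\quad \frac{9}{10\pi^3},\quad\frac{25725}{131072\pi^2},
$$
and $\kappa_n<b_n$ in each case.

\begin{thm}\label{thm:generators}
Let $n\ge3$. There is $C=C(n)$, and for every $b>\kappa_n$ there is $R=R(n,b)$, such that every lattice $\Gamma<H$ satisfies
$$
d(\Gamma)\le 1+b\,\covol(\Gamma)+C\,\thin_R(\Gamma).
$$
\end{thm}

The generators come from a variant of Toussaint's relative neighborhood graph \cite{To}, built on a Poisson process of very small intensity. Bounding the number of generators by the cost of a point process is an idea of Ab\'ert and Mellick \cite{AM}; see also Carderi \cite{Ca}. The limit of small intensity was used by Budzinski, Curien and Petri \cite{BCP} for Cheeger constants, and by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} for generators in higher rank. What we add is an explicit value in rank one, and the observation that it lies below the subgroup growth of some classical lattices. In dimension three the margin is about one percent.

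Theorem \ref{thm:generators} applies to maximal arithmetic lattices because of the following fact.

\begin{thm}\label{thm:maximal}
Let $n\ge3$ and $R>0$. As $\Gamma$ runs over the maximal arithmetic lattices of $H$ and $\covol(\Gamma)\to\infty$, we have $\thin_R(\Gamma)/\covol(\Gamma)\to0$.
\end{thm}

For $n=3$ this is due to Fr\k{a}czyk and Raimbault \cite{FR}. The general case follows from the methods of \cite{7s} and of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}. We claim no novelty for it, but include a proof in Section \ref{sec:maximal}.

The lower bounds come from virtually free quotients of the Borromean rings group and of the right-angled reflection groups of Potyagailo and Vinberg \cite{PV}. Such quotients of right-angled Coxeter groups were used to study subgroup growth by Baik, Petri and Raimbault \cite{BPR}. From now on $n\ge3$.

\section{Generators from a random set of points}\label{sec:generators}

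We start from a result of \cite[Section 2]{BGLS}, where the set $Y$ appears as a small positive sublevel set of a Morse function.

\begin{lem}\label{lem:Y}
There is $\epsilon=\epsilon(n)>0$ such that every lattice $\Gamma<H$ preserves a non-empty connected set $Y\subset\BH^n$ consisting of $\epsilon$-thick points.
\end{lem}

Let $N$ be a maximal $\Gamma$-invariant subset of $Y$ whose points are at mutual distance at least $\epsilon/2$. We call $N$ a \emph{net} for $\Gamma$, and join two of its points when their distance is less than $\epsilon$. The open $\epsilon/2$-balls around $N$ cover $Y$, so this graph is connected. Its degrees are bounded by some $\Delta=\Delta(n)$. The open $\epsilon/4$-balls around $N$ are disjoint and freely permuted by $\Gamma$. Let $v_0$ be the volume of one of them, and put $C=\Delta/v_0$.

Fix $\eta>0$ and a locally finite set $P\subset\BH^n$. A pair of distinct points $p,q$ at distance $\ell$ is \emph{essential} if there is no chain from $p$ to $q$ with at most three steps, each of length at most $\ell-\eta$, and with intermediate points in $P$.

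\begin{lem}\label{lem:chain}
Let $p,q\in P$ be at distance $\ell\le D$. They are joined by a chain of essential pairs of points of $P$, each of length at most $D$, which stays within distance $\lfloor\ell/\eta\rfloor D$ of $\{p,q\}$.
\end{lem}

\begin{proof}
If the pair is not essential, replace it by at most three pairs of length at most $\ell-\eta$. The new points are within $D$ of $\{p,q\}$. Now use induction on $\lfloor\ell/\eta\rfloor$.
\end{proof}

Suppose that $P$ is a Poisson process of intensity $\lambda$ on $\BH^n$. Let $\Pi_{\lambda,\eta}(\ell)$ be the probability that a given pair at distance $\ell$ is essential, and put
$$
I(\lambda,\eta)=\frac{\lambda^2\omega_{n-1}}{2}\int_0^\infty\Pi_{\lambda,\eta}(\ell)\sinh^{n-1}\ell\;d\ell .
$$
This is the expected number of essential pairs in $P$ per unit volume. In Section \ref{sec:constant} we prove:

\begin{prop}\label{prop:I}
$\inf_{\lambda,\eta>0}I(\lambda,\eta)\le\kappa_n$.
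\end{prop}

The next statement is more precise than Theorem \ref{thm:generators}, since it will also be used to count subgroups.

\begin{prop}\label{prop:graph}
Let $b>\kappa_n$. There are $R$ and $C'$, depending only on $n$ and $b$, with the following property. Let $\Lambda\le\Gamma$ be lattices and let $N$ be a net for $\Gamma$. Then there is a connected $\Lambda$-invariant graph $\mathcal X$ with vertices in $\BH^n$ such that:
\begin{itemize}
\item[(i)] $\Lambda$ acts freely on the vertices, every vertex is within $R$ of $N$, and every edge has length at most $R$;
\item[(ii)] the numbers $V$ and $E$ of $\Lambda$-orbits of vertices and of unoriented edges satisfy
$$
V\le C'\covol(\Lambda),\qquad E-V\le b\,\covol(\Lambda)+C\,\thin_R(\Lambda).
$$
\end{itemize}
\end{prop}

\begin{proof}
Choose $\lambda,\eta$ with $I=I(\lambda,\eta)<b$. Write $v(t)$ for the volume of a ball of radius $t$, and choose $D\ge3\epsilon$ with $I+Ce^{-\lambda v(D/3)}\le b$. Put
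$$
R_0=(\lfloor D/\eta\rfloor+1)D,\qquad R=2R_0+6D+\epsilon .
$$
In this proof thickness refers to $\Lambda$.

Take a Poisson process of intensity $\lambda$ on $\Lambda\backslash\BH^n$, and let $P$ be its preimage in $\BH^n$. Almost surely $P$ is a finite union of free orbits and is disjoint from $N$. Call $z\in N$ \emph{good} if it is $(R-\epsilon)$-thick and some point of $P$ lies within $D/3$ of it. For good $z$ choose such a point $p(z)$, equivariantly. Consider the graph on $N\cup P$ with the following edges:
\begin{itemize}
\item[(a)] the essential pairs in $P$ of length at most $D$ whose endpoints are $6D$-thick and within $R_0$ of $N$;
\item[(b)] the pairs $\{z,p(z)\}$ with $z$ good;
\item[(c)] the edges of $N$ with an endpoint that is not good.
\end{itemize}

Let $z,z'$ be good and adjacent in $N$. Then $p(z)$ and $p(z')$ are within $D$ of each other and of $z$. The chain given by Lemma \ref{lem:chain} stays within $R_0$ of $z$. Its points are therefore $6D$-thick, and it consists of edges of type (a). Since $N$ is connected, it follows that $N$ lies in a single component $\mathcal X$ of our graph. This component is $\Lambda$-invariant and satisfies (i).

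Let $E_a,E_b,E_c$ count the orbits of edges of each type. We have $E_b\le|\Lambda\backslash N|\le V$, so
$$
E-V\le E_a+E_c,\qquad V\le 2v_0^{-1}\covol(\Lambda)+2E_a .
$$

The open ball of radius $3D$ around a $6D$-thick point $p$ embeds in $\Lambda\backslash\BH^n$, so $P$ is a Poisson process in this ball. Whether a pair $\{p,q\}$ of length at most $D$ is essential is decided inside the ball. Also $q\notin\Lambda p$, so each orbit of edges of type (a) gives two orbits of ordered pairs. The Mecke formula now gives
$$
\mathbb E(E_a)\le I\,\covol(\Lambda).
$$

If $z\in N$ is not $(R-\epsilon)$-thick, then no point within $\epsilon/4$ of $z$ is $R$-thick. Hence there are at most $v_0^{-1}\thin_R(\Lambda)$ orbits of such $z$. There are at most $v_0^{-1}\covol(\Lambda)$ other orbits in $N$, and each fails to be good with probability $e^{-\lambda v(D/3)}$. Thus
$$
\mathbb E(E_c)\le C\,\thin_R(\Lambda)+Ce^{-\lambda v(D/3)}\covol(\Lambda).
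$$
So some $P$ satisfies $E_a+E_c\le b\,\covol(\Lambda)+C\,\thin_R(\Lambda)$. This gives both inequalities in (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generators}]
Take $\Lambda=\Gamma$. Choose a subtree $\mathcal T\subset\mathcal X$ containing exactly one vertex of each orbit. It uses $V-1$ orbits of edges. Every other orbit contains an edge from $\mathcal T$ to some translate $\gamma\mathcal T$. As $\mathcal X$ is connected and the action on vertices is free, these $E-V+1$ elements $\gamma$ generate $\Gamma$.
\end{proof}

\section{The density of essential pairs}\label{sec:constant}

In this section we prove Proposition \ref{prop:I}. Put $\tau=2\omega_{n-2}/(n-1)^2$ and substitute
$$
u=\lambda\tau e^{(n-1)\ell/2}.
$$
Since $\sinh\ell\le e^\ell/2$, we obtain
\begin{equation}\label{eq:I}
I(\lambda,\eta)\le c_n\int_{\lambda\tau}^\infty u\,\Pi_{\lambda,\eta}(\ell)\,du .
\end{equation}
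For fixed $u$, letting $\lambda\to0$ is the same as letting $\ell\to\infty$. Keeping $u$ fixed, define
$$
\Pi(u)=\limsup_{\eta\to0}\ \limsup_{\lambda\to0}\ \Pi_{\lambda,\eta}(\ell).
$$

\begin{lem}\label{lem:lune}
We have $\Pi(u)\le e^{-u}$ and $\inf I\le c_n\int_0^\infty u\,\Pi(u)\,du$.
\end{lem}

\begin{proof}
Let $L(\ell)$ be the volume of the set of points within $\ell-\eta$ of both $p$ and $q$. If the pair is essential, this set misses $P$. Hence $\Pi_{\lambda,\eta}(\ell)\le e^{-\lambda L(\ell)}$.

Describe a point by its distance $\rho$ from the line $pq$ and the position $s$ of its projection, measured from the midpoint of $p$ and $q$. The set in question is given by
$$
\cosh\rho\,\cosh(\ell/2+|s|)\le\cosh(\ell-\eta),
$$
and the volume element is $\omega_{n-2}\sinh^{n-2}\rho\cosh\rho\,d\rho\,ds$. For fixed $s$ and $\ell\to\infty$, the largest allowed $\rho$ satisfies $\sinh\rho\sim e^{\ell/2-|s|-\eta}$. By Fatou's lemma,
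$$
\liminf_{\ell\to\infty}\frac{L(\ell)}{e^{(n-1)\ell/2}}\ge\frac{\omega_{n-2}}{n-1}\int_{\BR}e^{-(n-1)(|s|+\eta)}ds=\tau e^{-(n-1)\eta}.
$$
This proves the first claim. It also shows that, for $\eta\le1$ and $\lambda$ small, the integrand in \eqref{eq:I} is at most $1$ for $u\le1$, and at most $u\exp(-e^{1-n}u/2)$ for $u\ge1$. We may therefore pass both upper limits under the integral sign.
\end{proof}

Since $\int_0^\infty ue^{-u}du=1$, Proposition \ref{prop:I} follows for $n\ge4$. For $n=3$ the bound $c_3=0.159\ldots$ is not good enough, and we use chains with three steps.

\begin{lem}\label{lem:three}
For $n=3$ we have $\int_0^\infty u\,\Pi(u)\,du\le0.84754$. In particular $\inf I<0.1349$.
\end{lem}

\begin{proof}
\emph{Step 1: the limiting process.} View $\BH^3$ as the set of positive definite Hermitian $2\times2$ matrices of determinant one, with $2\cosh d(Z,Z')=\mathrm{tr}(Z^{-1}Z')$. Take $p=\mathrm{diag}(e^{\ell/2},e^{-\ell/2})$ and $q=p^{-1}$, and write
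$$
Z=e^{\ell/2}\begin{pmatrix}\alpha&\zeta\\ \bar\zeta&\beta\end{pmatrix},\qquad
\zeta=\sqrt{\alpha\beta-e^{-\ell}}\;e^{i\psi}.
$$
The volume element is $\pi e^\ell d\mu$, where $d\mu=d\alpha\,d\beta\,d\psi/2\pi$. Here $\tau=\pi$, so $P$ is the part with $\alpha\beta\ge e^{-\ell}$ of a Poisson process $P_\infty$ of intensity $u\,d\mu$ on $\{\alpha,\beta>0\}$.

As $\ell\to\infty$, the quantity $2e^{-\ell}\cosh d$ tends to $\beta$ for the pair $(Z,p)$, to $\alpha$ for the pair $(Z,q)$, and to
$$
\delta(Z,Z')=\bigl|\sqrt{\alpha\beta'}\,e^{i(\psi'-\psi)}-\sqrt{\alpha'\beta}\bigr|^2
$$
for the pair $(Z,Z')$. If the limit is less than $1$, then $d\le\ell-\eta$ for small $\eta$ and large $\ell$. Consider the disjoint regions
$$
O=\{\alpha,\beta<1\},\qquad A=\{\beta<1<\alpha\},\qquad B=\{\alpha<1<\beta\}.
$$
Then $\Pi(u)$ is at most the probability that $P_\infty$ misses $O$ and contains no $Z\in A$, $Z'\in B$ with $\delta(Z,Z')<1$.

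For $Z\in A$ let $\nu(Z)=\mu\{Z'\in B:\delta(Z,Z')<1\}$. This vanishes for $\alpha\ge4$. Let $\nu^*$ be the largest value of $\nu$ on $P_\infty\cap A$, and let $m(t)=\mu\{Z\in A:\nu(Z)>t\}$. Since $\mu(O)=1$, conditioning on $P_\infty\cap A$ gives
$$
\Pi(u)\le e^{-u}\,\mathbb E\bigl(e^{-u\nu^*}\bigr)
=e^{-u}\Bigl(1-\int_0^\infty ue^{-ut}\bigl(1-e^{-um(t)}\bigr)dt\Bigr).
$$
Integrating against $u\,du$, we get
\begin{equation}\label{eq:gain}
\int_0^\infty u\,\Pi(u)\,du\le1-2\int_0^\infty\Bigl(\frac1{(1+t)^3}-\frac1{(1+t+m(t))^3}\Bigr)dt .
\end{equation}

\emph{Step 2: a lower bound for $\nu$.} Fix $Z\in A$ and $\alpha'\in(0,1)$. Put
$$
r=\alpha^{-1/2}<1,\qquad c=r\sqrt{\alpha'\beta}\le r,\qquad \xi=\sqrt{\beta'}\,e^{i(\psi'-\psi)}.
$$
The measure $d\beta'd\psi'/2\pi$ is $1/\pi$ times area in $\xi$, and the conditions on $Z'$ are $|\xi|>1$ and $|\xi-c|<r$. They hold for all $\xi=\xi_1+iy$ with
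$$
|y|\le 4r/5,\qquad \sqrt{1-y^2}<\xi_1<c+\sqrt{r^2-y^2},
$$
because $c-\sqrt{r^2-y^2}\le2/5<\sqrt{1-y^2}$ for such $y$. Put $F(y)=\int_{-y}^y\sqrt{1-s^2}\,ds$. The area of this set is at least $\frac85rc+r^2F(\frac45)-F(\frac45r)$.

The function $F$ is concave, with $F'(\frac45)=\frac65$ and $F(\frac45)=\frac{12}{25}+\arcsin\frac45$. Therefore
$$
r^2F(\tfrac45)-F(\tfrac45r)\ge-(1-r^2)F(\tfrac45)+\tfrac{24}{25}(1-r)\ge-(1-r^2)\arcsin\tfrac45 .
$$
Now use $\arcsin\frac45<\frac{14}{15}$ and integrate over $\alpha'$. This gives
$$
\nu(Z)\ge\frac{16}{15\pi}\cdot\frac{\sqrt\beta-\frac78(\alpha-1)}{\alpha}.
$$

\emph{Step 3: the integral.} Let $0\le s\le1$. As $16/(15\pi)>1/3$, we have $\nu(Z)>s/3$ whenever $(\alpha-1)(s+\frac78)<\sqrt\beta-s$. Hence
$$
m(s/3)\ge M(s):=\int_{s^2}^1\frac{\sqrt\beta-s}{s+7/8}\,d\beta=\frac{(1-s)^2(2+s)}{3(s+7/8)}.
$$
By \eqref{eq:gain}, the integral to be estimated is at most $1-\frac23\int_0^1g(s)\,ds$, where
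$$
g(s)=(1+s/3)^{-3}-(1+s/3+M(s))^{-3}.
$$
The function $M$ is decreasing, and hence so is $g$. The values of $g$ at $s=0.1,0.2,\dots,0.9$ exceed
$$
0.668,\ \ 0.529,\ \ 0.401,\ \ 0.288,\ \ 0.193,\ \ 0.117,\ \ 0.061,\ \ 0.025,\ \ 0.005
$$
respectively. So $\int_0^1g\ge0.2287$, which gives the first claim. The second follows from Lemma \ref{lem:lune}, since $0.84754/2\pi<0.1349$.
\end{proof}

This completes the proof of Proposition \ref{prop:I}.

\section{The thin part of a maximal arithmetic lattice}\label{sec:maximal}

In this section we prove Theorem \ref{thm:maximal}. Zariski density in $H$ is meant over $\BR$, also for $n=3$.

An arithmetic lattice $\Gamma<H$ determines a number field $k$, an archimedean place $v$ of $k$, and an absolutely simple adjoint $k$-group $\bG$. The group $\bG$ is compact at the other archimedean places, $H=\bG(k_v)^\circ$, and $\Gamma\subset\bG(k)$; see \cite[Section 1]{BP}. We use three known results.

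\begin{itemize}
\item[(A)] \emph{Borel density for invariant random subgroups} \cite[Section 2]{7s}. For a conjugation invariant probability measure on the Chabauty space of closed subgroups of $H$, almost every subgroup is trivial, equal to $H$, or discrete and Zariski dense.
\item[(B)] \emph{The arithmetic Margulis lemma} \cite{FHR}. There is $\epsilon_H>0$ such that, for every arithmetic lattice $\Gamma$ and every $z\in\BH^n$, the elements $\gamma\in\Gamma$ with $d(z,\gamma z)\le\epsilon_H[k:\BQ]$ generate a virtually nilpotent group.
\item[(C)] \emph{Strong approximation} \cite{We,Pi}. Let $\Theta\le\Gamma$ be finitely generated and Zariski dense, and suppose that its adjoint traces generate $k$. Then the closure $\overline\Theta$ in $\bG(\BA_f)$ contains the image of an open subgroup of $\widetilde\bG(\BA_f)$. Here $\BA_f$ denotes the finite adeles of $k$, and $\widetilde\bG$ is the simply connected cover.
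\end{itemize}

\begin{lem}\label{lem:bounded}
The maximal arithmetic lattices containing a given finitely generated Zariski dense subgroup $\Theta<H$ have bounded covolume.
\end{lem}

\begin{proof}
Let $\Gamma$ be such a lattice. We claim that the adjoint traces of $\Theta$ generate $k$. Otherwise an embedding $k\to\BC$ inducing $v$ agrees on these traces with a second embedding. Since $\Theta$ contains a loxodromic element, the traces are unbounded, so the second embedding also induces $v$. Then $n=3$ and the traces are real, contrary to Zariski density.

By Burnside's theorem the $k$-span of $\Ad(\Theta)$ is $\mathrm{End}_k(\mathrm{Lie}\,\bG)$. Thus $k$ and $\bG$ depend only on $\Theta$. By (C), the group $\Gamma_\Theta=H\cap\bG(k)\cap\overline\Theta$ contains a lattice.

The closure $\overline\Gamma$ in $\bG(\BA_f)$ is compact. So $H\cap\bG(k)\cap\overline\Gamma$ is discrete in $H$, and it equals $\Gamma$ by maximality. Hence $\Gamma$ contains $\Gamma_\Theta$, which does not depend on $\Gamma$.
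\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maximal}]
Suppose that $\Gamma_i$ are maximal arithmetic lattices with $\covol(\Gamma_i)\to\infty$ and $\thin_R(\Gamma_i)\ge\theta\,\covol(\Gamma_i)$ for some $\theta>0$. Let $\mu_i$ be the law of a random conjugate of $\Gamma_i$. We may assume that $\mu_i$ converges to a measure $\mu_\infty$.

Fix $o\in\BH^n$ and a compact symmetric identity neighborhood $U\subset H$ containing no non-trivial subgroup. Let
$$
\Omega=\bigl(\{h:d(o,ho)\le R\}\cup U^2\bigr)\setminus\mathrm{int}(U).
$$
If $o$ is not $R$-thick for a subgroup, then this subgroup meets $\Omega$. The subgroups meeting the compact set $\Omega$ form a closed set, which therefore has $\mu_\infty$-measure at least $\theta$. By (A), the support of $\mu_\infty$ contains a subgroup $L$ that is either $H$ or discrete and Zariski dense. After conjugating and passing to a subsequence, $\Gamma_i\to L$.

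Choose $g_1,\dots,g_s\in L$ such that $g_1$ is loxodromic and the $\Ad(g_j)$ have the same real span as $\Ad(H)$. Both conditions are open. They imply that the group generated is infinite and irreducible on $\mathrm{Lie}\,H$, hence Zariski dense. So for large $i$ there are homomorphisms $\rho_i$ from the free group $F_s$ to $\Gamma_i$ with Zariski dense image, whose values on the generators tend to $g_1,\dots,g_s$. By (B), the fields $k_i$ of the $\Gamma_i$ have bounded degree.

Fix $w\in F_s$. The adjoint trace of $\rho_i(w)$ is an algebraic integer in $k_i$. It converges at the distinguished place and is bounded by $\dim H$ at the others. It therefore takes finitely many values and is eventually constant.

The character of a representation of $F_s$ of given dimension is determined by its values on a fixed finite set of words. So for large $i$ the irreducible real representations $\Ad\circ\rho_i$ have the same character, and are equivalent. By Zariski density the equivalences induce automorphisms of $H$. These preserve covolume, arithmeticity and maximality. After applying them, all $\Gamma_i$ with $i$ large contain one finitely generated Zariski dense subgroup. This contradicts Lemma \ref{lem:bounded}.
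\end{proof}

Let $\mathrm{MAL}_H(x)$ be the number of conjugacy classes of maximal arithmetic lattices of covolume at most $x$. By \cite[Theorem 1.6]{BGLS} for $n=3$ and \cite[Theorem 1]{Be} for $n\ge4$,
\begin{equation}\label{eq:MAL}
\mathrm{MAL}_H(x)\le x^{\log x}\qquad(x\gg0).
\end{equation}
In particular it is finite, and Theorems \ref{thm:generators} and \ref{thm:maximal} give:

\begin{cor}\label{cor:maxrank}
Let $b>\kappa_n$. Apart from finitely many conjugacy classes, the maximal arithmetic lattices in $H$ satisfy $d(\Gamma)\le b\,\covol(\Gamma)$.
\end{cor}

\section{Counting subgroups of a fixed lattice}\label{sec:subgroups}

\subsection{Subgroups with a small thin part}
The next bound is in the spirit of the inequality between sofic dimension and cost \cite{DKP}.

\begin{prop}\label{prop:thick}
Let $b>\kappa_n$, let $R$ be as in Proposition \ref{prop:graph}, and let $\theta>0$. For every lattice $\Gamma<H$, the number of conjugacy classes of subgroups $\Lambda\le\Gamma$ with $\covol(\Lambda)\le x$ and $\thin_R(\Lambda)\le\theta x$ is at most $x^{(b+C\theta+o(1))x}$.
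\end{prop}

\begin{proof}
Fix $o\in\BH^n$ and a net $N$ for $\Gamma$. Since $\Gamma\backslash N$ is finite, $N$ lies within some distance $R'$ of $\Gamma o$.

Given $\Lambda$, take the graph $\mathcal X$ of Proposition \ref{prop:graph}. For each vertex $z$ choose $\gamma_z\in\Gamma$ with $d(z,\gamma_zo)\le R+R'$, in such a way that $\gamma_{hz}=h\gamma_z$ for $h\in\Lambda$. Label the oriented edge $(z,z')$ by $\gamma_z^{-1}\gamma_{z'}$. The labels are $\Lambda$-invariant, and they lie in a finite set $S\subset\Gamma$ that does not depend on $\Lambda$.

We obtain a finite connected labeled graph $\Lambda\backslash\mathcal X$, in which an edge reversed by an element of $\Lambda$ is recorded as a loop. The products of the labels along closed paths at the image of $z$ form the group $\gamma_z^{-1}\Lambda\gamma_z$. So this labeled graph determines $\Lambda$ up to conjugacy.

The graph consists of a spanning tree on $V\le C'x$ vertices and $r\le1+(b+C\theta)x$ further edges. There are at most $(4|S|)^V$ rooted trees on $V$ vertices with labeled edges. The further edges may be taken to be distinct triples (vertex, vertex, label), so the number of choices for them is at most
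$$
\frac{(V^2|S|)^r}{r!}\le V^r|S|^re^V .
$$
Summing over $V$ and $r$ gives $e^{O(x)}x^{(b+C\theta)x}$.
\end{proof}

\subsection{Conjugacy in $H$}
For the lower bounds we must know that few subgroups of $\Gamma$ are conjugate in $H$. In \cite{BGLS} this is done with the congruence topology. The following crude bound is enough here.

\begin{lem}\label{lem:conj}
For every lattice $\Gamma<H$ there is $c$ such that a subgroup $\Lambda\le\Gamma$ of index at most $m$ is conjugate in $H$ to at most $e^{cm}$ subgroups of $\Gamma$.
\end{lem}

\begin{proof}
The constants $C_i$ below depend only on $\Gamma$ and a point $o\in\BH^n$. The Schreier generators of $\Lambda$ move $o$ by at most $C_1m$. View $H$ as $\mathrm{SO}(n,1)^\circ$. Some $t\le(n+1)^2$ of these generators, say $g_1,\dots,g_t$, have the same commutant in $\mathrm M_{n+1}(\BR)$ as $\Lambda$. Their common centralizer in $H$ is thus trivial.

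Suppose that $h\Lambda h^{-1}\le\Gamma$. Then the elements of $\Gamma$ that move $ho$ by at most $C_1m$ generate a lattice. Now $\Gamma$ acts cocompactly on the complement of an invariant family of disjoint open horoballs, possibly empty. If $ho$ were at depth more than $C_1m$ in one of these horoballs, all those elements would preserve it, which is impossible. So $ho$ is within $C_2m$ of $\Gamma o$.

After multiplying $h$ on the left by an element of $\Gamma$, we have $d(o,ho)\le C_2m$. The elements $hg_jh^{-1}\in\Gamma$ then move $o$ by at most $C_3m$, and they determine $h$. This leaves at most $e^{C_4m}$ choices for $h$. Finally, $h\Lambda h^{-1}$ has index at most $m$ in $\Gamma$, so it has at most $m$ conjugates in $\Gamma$.
\end{proof}

\subsection{Lattices with many subgroups}

\begin{prop}\label{prop:lower}
For $3\le n\le8$ there is an arithmetic lattice $\Gamma_n<H$ with
$$
\liminf_{m\to\infty}\frac{\log s_m(\Gamma_n)}{m\log m}>a_n\,\covol(\Gamma_n).
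$$
The lattice $\Gamma_3$ is torsion free.
\end{prop}

\begin{proof}
Let $Q$ be a finitely generated virtually free group with Euler characteristic $\chi<0$. A free subgroup of index $i$ has rank $1-i\chi$, and a free group of rank $r$ has at least $(m!)^{r-1}$ subgroups of index $m$ \cite[Chapter 2]{LS}. Hence $\log s_m(Q)\ge(-\chi+o(1))m\log m$. It is therefore enough to find $\Gamma_n$ with a quotient $Q$ such that $-\chi(Q)>a_n\covol(\Gamma_n)$.

For $n=3$ take the group of the Borromean rings. It is a torsion free subgroup of index $24$ in $\PSL_2(\BZ[i])$, of covolume $7.3277\ldots$; see \cite{MR}. Deleting one ring leaves a trivial link with two components, so $\Gamma_3$ maps onto the free group of rank two. Here $-\chi=1$, and $1/7.3278>0.136$.

For $4\le n\le8$ let $P^n$ be the right-angled polyhedron of \cite{PV}. We use the following facts from \cite{PV,ERT}. Its reflection group $W_n$ has finite index in $\mathrm{PO}(n,1;\BZ)$. Its facets correspond to the vertices of the Gosset polytope $(n-4)_{21}$, and two facets are adjacent exactly when the vertices are. Its volume is listed in the table below, where $L(4)=1-3^{-4}+5^{-4}-\cdots$.

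Given a set $J$ of facets, killing the reflections in all other facets maps $W_n$ onto the right-angled Coxeter group $Q$ of the graph induced on $J$. If $J$ omits a facet, the kernel contains a reflection. Then $\Gamma_n=W_n\cap H$, which has covolume $2\vol(P^n)$, also maps onto $Q$. We choose $J$ as follows.
\begin{itemize}
\item $n=4$. The vertices are the $2$-subsets of $\{1,\dots,5\}$, adjacent when they meet. Take $12,34,35,45$.
\item $n=5$. The vertices are the binary words of length $5$ and even weight, adjacent at Hamming distance $2$. Take $00000$, $11000$, $10111$, $01111$.
\item $n=6$. The vertices are the $27$ lines on a cubic surface, adjacent when skew. Take three coplanar lines.
\item $n=7$. The vertices are the permutations of $\pm(3,3,-1,\dots,-1)\in\BR^8$, adjacent when their inner product is $8$. Take the four vectors whose entries $3$ are in positions $12$, $34$, $56$, $78$.
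\item $n=8$. The vertices are the roots of $E_8$, adjacent at angle $\pi/3$. Take eight orthogonal roots and their negatives.
\end{itemize}
With $Z_2$ the group of order two, we obtain:
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c}
n&\vol(P^n)&Q&-\chi(Q)&-\chi(Q)/\covol(\Gamma_n)\\ \hline
4&\pi^2/12&Z_2*Z_2^3&3/8&0.2279\ldots\\
5&7\zeta(3)/8&Z_2^2*Z_2^2&1/2&0.2376\ldots\\
6&\pi^3/15&Z_2^{*3}&1/2&0.1209\ldots\\
7&8L(4)&Z_2^{*4}&1&0.0631\ldots\\
8&136\pi^4/105&Z_2^{*16}&7&0.0277\ldots
\end{array}
$$
In each row the last entry exceeds $a_n$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

The upper bounds hold in every dimension, and we prove them in this form.

\begin{thm}\label{thm:upper}
Let $n\ge3$ and $b>\kappa_n$. There are a finite set $\mathcal F$ of maximal arithmetic lattices and $R,\theta>0$ with the following property. For $x\gg0$, all but at most $x^{bx}$ of the classes counted by $\AL_H(x)$ are represented by a subgroup $\Lambda$ of a member of $\mathcal F$ with $\thin_R(\Lambda)>\theta x$.
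\end{thm}

\begin{proof}
Choose $b'$ with $\kappa_n<b'<b$. Let $\mathcal F$ be a set of representatives for the classes of maximal arithmetic lattices with $\covol(\Gamma)<1$ or $d(\Gamma)>b'\covol(\Gamma)$. It is finite by Corollary \ref{cor:maxrank}.

Every arithmetic lattice lies in a maximal one. Let $\Gamma$ be a maximal arithmetic lattice of covolume $y\le x$ that is not conjugate to a member of $\mathcal F$. Its subgroups of covolume at most $x$ have index at most $m=\lfloor x/y\rfloor\le x$, and their number is
$$
s_m(\Gamma)\le m^{d(\Gamma)m}\le x^{b'x}.
$$
By \eqref{eq:MAL}, all such $\Gamma$ together contribute at most $x^{b'x+\log x}$ classes.

Now take $R=R(n,b')$ and $\theta>0$ with $b'+C\theta<b$. By Proposition \ref{prop:thick}, the finitely many members of $\mathcal F$ contribute at most $x^{(b'+C\theta+o(1))x}$ classes with $\thin_R\le\theta x$. For $x\gg0$ the sum of the two contributions is at most $x^{bx}$.
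\end{proof}

\subsection{The proof of Theorems \ref{thm:manifolds}, \ref{thm:lattices} and \ref{thm:thin}}
By Proposition \ref{prop:lower} and Lemma \ref{lem:conj}, for $x\gg0$ the subgroups of $\Gamma_n$ of covolume at most $x$ fall into at least $x^{a_nx}$ conjugacy classes of $H$. This is Theorem \ref{thm:lattices}(i). Since $\Gamma_3$ is torsion free, it also shows that there are at least $x^{0.136x}$ arithmetic $3$-manifolds of volume at most $x$.

Theorem \ref{thm:upper} with $b=b_n$ gives Theorem \ref{thm:lattices}(ii) and the first assertion of Theorem \ref{thm:thin}. The second assertion follows because $a_n>b_n$. Theorem \ref{thm:manifolds} follows because $a_3-b_3=1/1000$. \qed

\subsection{The proof of Corollary \ref{cor:rate}}
Denote the upper limit by $\sigma_H$. For an arithmetic lattice $\Gamma$ of covolume $y$, Lemma \ref{lem:conj} gives $\AL_H(my)\ge e^{-cm}s_m(\Gamma)$. Hence $\sigma_H\ge\sigma(\Gamma)/y$.

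In the other direction, Theorem \ref{thm:lattices}(ii) gives
$$
\AL_H(x)\le x^{b_nx}+\sum_{\Gamma\in\mathcal F}s_{\lfloor x/\covol(\Gamma)\rfloor}(\Gamma)\qquad(x\gg0).
$$
As $\sigma_H\ge a_n>b_n$ and $\mathcal F$ is finite, some $\Gamma\in\mathcal F$ satisfies $\sigma(\Gamma)/\covol(\Gamma)\ge\sigma_H$.

Finally, suppose that no conjugate of an arithmetic lattice $\Gamma$ is commensurable with a member of $\mathcal F$. Then all its finite index subgroups are among the exceptions in Theorem \ref{thm:lattices}(ii). By Lemma \ref{lem:conj}, $\sigma(\Gamma)/\covol(\Gamma)\le b_n<\sigma_H$. \qed

\begin{rem}
The same proof shows that $\log\AL_H(x)/(x\log x)$ converges as soon as $\log s_m(\Gamma)/(m\log m)$ converges for one lattice $\Gamma$ attaining the maximum.
\end{rem}

\end{document}
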